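\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cM{\mathcal{M}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\renewcommand{\epsilon}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Decay and scattering for Schr\"odinger--Poisson]{Dispersive decay and modified scattering for the Schr\"odinger--Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the full range of linear dispersive estimates for the Schr\"odinger--Poisson equation on $\R^3$ when the initial data are small in the scaling-critical space $L^{3/2}$. No weights or derivatives are assumed. The same estimates hold for every solution, of any size, with a finite critical spacetime norm. In the repulsive case we also prove modified scattering for all data of finite energy and variance, with no restriction on size or symmetry.
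\end{abstract}

\maketitle

\section{Introduction}

Our subject is the long-time behavior of the \emph{Schr\"odinger--Poisson equation}, also called the Hartree equation with Coulomb interaction:
\begin{equation}\label{SP}\tag{SP}
\begin{cases}
iu_t+\frac12\Delta u=Vu,\qquad V=\pm|x|^{-1}*|u|^2,\\
u(0,x)=u_0(x)\in L^2(\R^3).
\end{cases}
\end{equation}
The interaction is repulsive for the sign $+$ and attractive for the sign $-$.

The class of solutions is invariant under $u(t,x)\mapsto\lambda^2u(\lambda^2t,\lambda x)$. This scaling preserves the norm of the data in $L^{3/2}$ and in the larger Lorentz space $L^{3/2,2}$. It also preserves the spacetime quantity
\begin{equation}\label{intro/A}
A(u)=\int_0^\infty t^{1/4}\|u(t)\|_{L^4}^2\,dt .
\end{equation}
We call all of these \emph{scaling-critical}.

The Cauchy theory of \eqref{SP} is classical. We quote what we need from \cite{Castella,Cazenave,GV80}, writing $\Sigma=\{f\in H^1:xf\in L^2\}$.

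\begin{theorem}[Well-posedness]\label{wp}
Each $u_0\in L^2(\R^3)$ gives rise to a unique global solution $u\in C_tL^2_x\cap L^{8/3}_{t,\mathrm{loc}}L^4_x$ of \eqref{SP}, and $\|u(t)\|_{L^2}$ is constant. If $u_0\in\Sigma$, then $u\in C_t\Sigma$ and
\begin{equation}\label{intro/pc}
\|(x+it\nabla)u(t)\|_{L^2}^2+t^2\int V|u|^2(t)\,dx=\|xu_0\|_{L^2}^2+\int_0^t s\int V|u|^2(s)\,dx\,ds .
\end{equation}
\end{theorem}

Free waves obey the dispersive estimate
\begin{equation}\label{intro/linear}
\|e^{it\Delta/2}f\|_{L^p}\lesssim|t|^{-3(\frac12-\frac1p)}\|f\|_{L^{p'}},\qquad 2\le p\le\infty .
\end{equation}
A wave that spreads at this rate generates a potential of size $|t|^{-1}$, which is not integrable in time. Thus \eqref{SP} is a \emph{long-range} equation: its solutions are not asymptotically free \cite{Glassey}, and a correction to the phase is needed. Both the decay rate \eqref{intro/linear} and the corrected asymptotics, known as \emph{modified scattering}, have been established for data that are small in weighted spaces above scaling. This leaves two questions. Do they hold at critical scaling, and without weights? What survives for large data?

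We answer the first question affirmatively. The decay statement is as follows.

\begin{theorem}\label{small}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $u$ solve \eqref{SP}, with either sign, where $u_0\in L^2$ and $\|u_0\|_{L^{3/2,2}}\le\epsilon_0$. Then $A(u)\lesssim\|u_0\|_{L^{3/2,2}}^2$. Moreover, if $2\le p\le\infty$ and $u_0\in L^{p'}$, then
\begin{equation}\label{intro/decay}
\|u(t)\|_{L^p}\lesssim|t|^{-3(\frac12-\frac1p)}\|u_0\|_{L^{p'}}\qtq{for all}t\ne0 .
\end{equation}
The implicit constants are absolute.
\end{theorem}

The mass and the $L^{p'}$ norm may be arbitrarily large, and the hypotheses are translation invariant. The theorem applies in particular to data that are small in $L^{3/2}$. In the attractive case there is a standing wave $e^{it}Q$ with $Q$ smooth and rapidly decaying \cite{Lieb}, so smallness cannot be dropped. Since $\|\lambda^2Q(\lambda\cdot)\|_{L^q}=\lambda^{2-3/q}\|Q\|_{L^q}$, smallness in $L^q$ does not suffice for any $q\ne\frac32$.

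Smallness enters only through the bound on $A(u)$.

\begin{theorem}\label{conditional}
Let $u$ solve \eqref{SP}, with either sign, and suppose that $A(u)<\infty$. If $2\le p\le\infty$ and $u_0\in L^2\cap L^{p'}$, then
\begin{equation*}
\|u(t)\|_{L^p}\le e^{C[A(u)+A(u)^2]}\,t^{-3(\frac12-\frac1p)}\|u_0\|_{L^{p'}}\qtq{for all}t>0,
\end{equation*}
where $C$ is an absolute constant.
\end{theorem}

For example, if $u_0\in L^1\cap L^2$ and $\|u(t)\|_{L^4}=O(t^{-\beta})$ as $t\to\infty$ for some $\beta>\frac58$, then $u$ decays at the linear rate in every $L^p$ with $2\le p\le\infty$. The same critical bound determines the asymptotics of the solution.

\begin{theorem}\label{critical scattering}
Let $u$ solve \eqref{SP}, with either sign, and suppose that $A(u)<\infty$. Set $\Phi(t,y)=\int_1^tV(s,sy)\,ds$. Then there exists $w_+\in L^2$ such that
\begin{equation*}
\lim_{t\to\infty}\Big\|u(t,x)-(it)^{-3/2}e^{i|x|^2/2t-i\Phi(t,x/t)}w_+(x/t)\Big\|_{L^2_x}=0 .
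\end{equation*}
\end{theorem}

Our last theorem addresses the second question. For the repulsive equation, modified scattering holds for all data in $\Sigma$. No spacetime bound is assumed, the phase correction is explicit, and the convergence takes place in the energy space.

\begin{theorem}\label{large}
Let $u$ solve the repulsive equation \eqref{SP} with $u_0\in\Sigma$. Then there exists $u_+\in H^1$ such that
\begin{equation*}
\lim_{t\to\infty}\big\|u(t)-e^{it\Delta/2}e^{-i\phi_+(-i\nabla)\log t}u_+\big\|_{H^1}=0,\qtq{where}\phi_+=|\cdot|^{-1}*|\widehat{u_+}|^2 .
\end{equation*}
\end{theorem}

The symmetry $u(t)\mapsto\overline{u(-t)}$ gives the corresponding statements for negative times. We do not prove that $A(u)$ is finite for every solution in Theorem~\ref{large}. Decay at the linear rate for arbitrary large data therefore remains open, although Theorem~\ref{conditional} reduces it to this one bound. Nor do we claim that $u_+$ lies in $\Sigma$ or that it determines $u$.

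\subsection*{Prior work}
Theorems~\ref{small} and~\ref{conditional} are modeled on the results of Fan, Killip, Vi\c{s}an, and Zhao \cite{FKVZ} for the mass-critical nonlinear Schr\"odinger equation and of Kowalski \cite{Kowalski} for the energy-critical one. Later extensions include \cite{JSL,JL,QS}. We take our strategy from \cite{FKVZ,Kowalski}. A single copy of $u$ carries the decay, while the others are placed in a scaling-critical spacetime norm, so that the resulting estimate is linear in $\|u_0\|_{L^{p'}}$. From \cite{Kowalski} we also borrow two devices: cutting an interaction where time and frequency are parabolically related, and obtaining a spacetime bound by balancing two estimates of different scaling.

Those papers treat equations whose solutions scatter, and they estimate the Duhamel integral in norm. For \eqref{SP} this loses a logarithm. We instead regard $V$ as an external potential and prove a scale-invariant dispersive estimate that allows long-range potentials, Proposition~\ref{linear}. Its proof combines the phase correction of Dollard \cite{Dollard}, a shrinking radius of analyticity as in the abstract Cauchy--Kovalevskaya theorem \cite{Nirenberg}, and the expansion of a potential into plane waves, familiar from \cite{AHK,JSS}. Dispersive estimates for other classes of time-dependent potentials can be found in \cite{Fujiwara,RS}.

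For \eqref{SP} itself, Hayashi and Naumkin \cite{HN} proved $L^\infty$ decay and modified scattering for data that are small in $H^\sigma\cap\langle x\rangle^{-\sigma}L^2$ with $\sigma>\frac32$; see also Kato and Pusateri \cite{KP}. Hayashi, Naumkin, and Ozawa \cite{HNO} lowered the requirement for modified scattering to $\sigma>\frac12$. By H\"older's inequality,
\begin{equation*}
\|f\|_{L^{3/2,2}}\lesssim\big\||x|^{1/2}f\big\|_{L^2},
\end{equation*}
so our smallness assumption is weaker than even the endpoint $\sigma=\frac12$. The phase in Theorem~\ref{critical scattering} is less explicit than in those works. For the one-dimensional cubic equation, Chen \cite{Chen} has shown that a purely logarithmic phase can fail for unweighted data.

For large data in the repulsive case, \eqref{intro/pc} yields decay at rates slower than \eqref{intro/linear}; see \cite{DF,HO,SS}. Solutions with prescribed modified asymptotics were constructed by Ginibre and Ozawa \cite{GO} for small final states, and by Ginibre and Velo \cite{GV00} and Nakanishi \cite{Nakanishi} for large ones. That \emph{every} solution with data in $\Sigma$ has an asymptotic state was known for short-range interactions, by Tsutsumi and Yajima \cite{TY} and Hayashi and Tsutsumi \cite{HT}, and for the integrable defocusing cubic equation, by Deift and Zhou \cite{DZ}. To our knowledge, the Coulomb case was open.

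The proof of Theorem~\ref{large} does not use Proposition~\ref{linear}. It rests on Lemma~\ref{two times}, which also gives Theorem~\ref{critical scattering} and is a long-range version of the two-time comparison in \cite{TY}. The additional step is to truncate the solution at height comparable to $\sqrt t$ in pseudoconformal variables. The upgrade from $L^2$ to $H^1$ follows an idea of Burq, Georgiev, Tzvetkov, and Visciglia \cite{BGTV}.

\subsection*{Notation}
We write $X\lesssim Y$ when $X\le CY$. Constants are absolute unless we say otherwise. The Fourier transform $\mathcal Ff=\widehat f$ is normalized to be unitary, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing.

For $\lambda\ge0$, let $\cA_\lambda$ be the space of functions $g(y)=\int e^{ia\cdot y}\,d\mu(a)$, with $\mu$ a complex measure, for which
\begin{equation*}
\|g\|_{\cA_\lambda}=\int e^{\lambda|a|}\,d|\mu|(a)<\infty .
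\end{equation*}
This is a Banach algebra, $\|g\|_{L^\infty}\le\|g\|_{\cA_\lambda}$, and the free propagator acts on it isometrically. Differentiation maps $\cA_\lambda$ boundedly into $\cA_{\lambda'}$ for $\lambda'<\lambda$.

We use Lorentz spaces through the identity $L^{3/2,2}=(L^{4/3},L^2)_{1/3,2}$; see \cite{BL}. In discrete form, it states that
\begin{equation}\label{notation/K}
\|f\|_{L^{3/2,2}}^2\sim\sum_{j\in\Z}\ \inf_{f=f_0+f_1}\Big(2^{-j/8}\|f_0\|_{L^{4/3}}+2^{j/4}\|f_1\|_{L^2}\Big)^2 .
\end{equation}

\section{Linear theory}

In this section $V$ is a given potential. The dimension $d\ge1$ is arbitrary until Section~\ref{sec:lorentz}.

\begin{definition}
A real function $V$ on $[0,\infty)\times\R^d$ is \emph{admissible} if
\begin{equation*}
V(t,x)=\int e^{ik\cdot x}\nu(t,k)\,dk\qtq{with}\nu\in L^1([0,T]\times\R^d)\text{ for all }T<\infty .
\end{equation*}
In this case we set
\begin{equation*}
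N(V)=\int_0^\infty\!\!\int\min\big(1,\sqrt t\,|k|\big)\,|\nu(t,k)|\,dk\,dt .
\end{equation*}
\end{definition}

An admissible potential belongs to $L^1_{t,\mathrm{loc}}L^\infty_x$. The equation $i\psi_t+\frac12\Delta\psi=V\psi$ therefore has a unique unitary propagator $U_V(t,s)$ on $L^2$, obtained by iterating the Duhamel formula. Bounds on $U_V$ between other Lebesgue spaces will always refer to its action on functions that also lie in $L^2$.

\begin{proposition}[Dispersive estimate for long-range potentials]\label{linear}
Let $V$ be admissible with $N=N(V)<\infty$. For all $2\le p\le\infty$ and all distinct $s,t\ge0$,
\begin{equation*}
\|U_V(t,s)\|_{L^{p'}\to L^p}\le e^{C(N+N^2)}\,|t-s|^{-d(\frac12-\frac1p)} .
\end{equation*}
\end{proposition}

We will divide $V$ at frequency $|k|\sim t^{-1/2}$. The low frequencies need not be integrable in time, but their main effect is to rotate the phase. The high frequencies are integrable in time, and each of them acts as a Galilean boost.

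\subsection{Low frequencies}

\begin{lemma}\label{low}
Let $N\ge0$ and $R=1+2eN$. Suppose that $V$ is admissible, that $\nu$ is supported where $R\sqrt t\,|k|\le1$, and that
\begin{equation*}
\int_0^\infty n(t)\,dt\le N,\qtq{where}n(t)=\int\sqrt t\,|k|\,|\nu(t,k)|\,dk .
\end{equation*}
Then for all $T>0$,
\begin{equation*}
\|U_V(T,0)\|_{L^1\to L^\infty}\le\exp\big(\tfrac e2N+e^2N^2\big)(2\pi T)^{-d/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Setting $V=0$ for $t<t_0$ changes $U_V(T,0)$ by at most $\int_0^{t_0}\|V\|_{L^\infty}dt$ in the $L^2$ operator norm. The claim is a bound on $\langle U_V(T,0)f,g\rangle$ for $f,g\in L^1\cap L^2$, so it survives the limit $t_0\to0$. We may thus assume that $V$ vanishes on $[0,t_0)$ for some $0<t_0<T$.

We first represent the kernel of the propagator. For $x_0\in\R^d$ and $s,t>0$, define
\begin{equation*}
[\Lambda_tg](x)=(2\pi it)^{-d/2}e^{i|x-x_0|^2/2t}g\big(\tfrac{x-x_0}t\big)\qtq{and}S(t,s)=e^{\frac i2(\frac1s-\frac1t)\Delta}.
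\end{equation*}
If $g=e^{ia\cdot y}$, then $\Lambda_sg=e^{-i|a|^2/2s}e^{is\Delta/2}\delta_{x_0-a}$. By superposition,
\begin{equation}\label{low/intertwine}
e^{i(t-s)\Delta/2}\Lambda_sg=\Lambda_tS(t,s)g\qtq{for all}g\in\cA_0,
\end{equation}
in the sense of tempered distributions. We also have $V(t)\Lambda_tg=\Lambda_t[W(t)g]$, where $W(t,y)=V(t,x_0+ty)$.

For $t\le T$, the frequencies of $W(t)$ are $a=tk$ and satisfy $|a|\le\sqrt T$. Hence $W\in L^1([t_0,T];\cA_\lambda)$ for every $\lambda$, with norm independent of $x_0$. The equation
\begin{equation}\label{low/v}
v(t)=1-i\int_{t_0}^tS(t,s)W(s)v(s)\,ds
\end{equation}
can therefore be solved by iteration in every $C([t_0,T];\cA_\lambda)$, uniformly in $x_0$. Apply $\Lambda_t$ to an iterate and integrate against $f(x_0)\,dx_0$, where $f\in L^1\cap L^2$. By \eqref{low/intertwine} and induction, the result is the corresponding Duhamel iterate for $U_V(t,0)f$. In the limit we see that $U_V(T,0)$ has integral kernel $[\Lambda_Tv(T)](x)$. It remains to bound $\|v(T)\|_{L^\infty}$ uniformly in $x_0$.

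To do so, we remove the phase. Let $\Phi(t)=\int_0^tW(s)\,ds$ and $w=e^{i\Phi}v$. Since $\Phi$ is real, $|w|=|v|$. The functions $\Phi$, $v$, and $w$ are absolutely continuous on $[t_0,T]$ with values in every $\cA_\lambda$. From \eqref{low/v} we obtain $w(t_0)=1$ and
\begin{equation}\label{low/w}
iw_t+\frac1{2t^2}\Delta w=F:=\frac1{2t^2}\Big(2i\nabla\Phi\cdot\nabla w+i(\Delta\Phi)w+|\nabla\Phi|^2w\Big).
\end{equation}
For $g=\int e^{ia\cdot y}d\mu(a)$ and $j\in\{0,1,2\}$, put
\begin{equation*}
\|g\|_{j,t}=\int|a|^je^{R|a|/\sqrt t}\,d|\mu|(a).
\end{equation*}
The exponential weight is submultiplicative, so at each time $t$,
\begin{equation}\label{low/F}
\|F\|_{0,t}\le t^{-2}\|\Phi\|_{1,t}\|w\|_{1,t}+h(t)\|w\|_{0,t},\qquad h(t)=\frac{\|\Phi(t)\|_{2,t}+\|\Phi(t)\|_{1,t}^2}{2t^2}.
\end{equation}
For $s\le t$, the frequencies $a=sk$ of $W(s)$ satisfy $R|a|/\sqrt t\le1$ and $|a|\le\sqrt s$. It follows that
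\begin{equation}\label{low/Phi}
\|\Phi(t)\|_{1,t}\le e\int_0^t\sqrt s\,n(s)\,ds\le eN\sqrt t\qtq{and}\|\Phi(t)\|_{2,t}\le e\int_0^ts\,n(s)\,ds .
\end{equation}
By Fubini's theorem,
\begin{equation}\label{low/h}
\begin{split}
\int_{t_0}^Th(t)\,dt&\le\frac e2\int_0^\infty s\,n(s)\int_s^\infty\frac{dt}{t^2}\,ds+\frac{e^2N}2\int_0^\infty\sqrt s\,n(s)\int_s^\infty\frac{dt}{t^{3/2}}\,ds\\
&\le\tfrac e2N+e^2N^2 .
\end{split}
\end{equation}

The first term in \eqref{low/F} loses a derivative, which we recover from the decrease of the weight in time. Define
\begin{equation*}
Y(t)=1+\int_{t_0}^t\|F(s)\|_{0,t}\,ds\qtq{and}Z(t)=\int_{t_0}^t\|F(s)\|_{1,t}\,ds .
\end{equation*}
The Duhamel formula for \eqref{low/w} gives $\|w(t)\|_{0,t}\le Y(t)$ and $\|w(t)\|_{1,t}\le Z(t)$. Using \eqref{low/F}, \eqref{low/Phi}, and $R\ge2eN$, we find
\begin{equation*}
Y'(t)=\|F(t)\|_{0,t}-\tfrac R2t^{-3/2}Z(t)\le\big(eN-\tfrac R2\big)t^{-3/2}Z(t)+h(t)Y(t)\le h(t)Y(t).
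\end{equation*}
As $Y(t_0)=1$ and $\|v(T)\|_{L^\infty}\le Y(T)$, the lemma follows from \eqref{low/h} and Gronwall's inequality.
\end{proof}

\subsection{High frequencies}
The hypotheses of Lemma~\ref{low} involve only $|\nu|$. They are thus unaffected when $V$ is translated along an arbitrary continuous path. The next lemma explains why this is useful.

\begin{lemma}\label{boosts}
Let $V$ be admissible, $0<s_1<\dots<s_m<T$, and $k_1,\dots,k_m\in\R^d$. Then
\begin{equation}\label{boosts/product}
U_V(T,s_m)e^{ik_m\cdot x}U_V(s_m,s_{m-1})\cdots e^{ik_1\cdot x}U_V(s_1,0)=G\,U_{V^*}(T,0),
\end{equation}
where $G$ is an isometry of $L^\infty$ and $V^*(t,x)=V\big(t,x+\sum_jk_j(t-s_j)_+\big)$.
\end{lemma}

\begin{proof}
Write $k=k_m$ and $s=s_m$, and let $\widetilde V(t,x)=V(t,x+k(t-s)_+)$. Suppose that $\psi$ solves the equation with potential $\widetilde V$ for $t\ge s$. Then
\begin{equation*}
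[G_m(t)\psi(t)](x):=e^{ik\cdot x-i|k|^2(t-s)/2}\psi\big(t,x-k(t-s)\big)
\end{equation*}
solves the equation with potential $V$, and it equals $e^{ik\cdot x}\psi(s)$ at time $s$. Hence
\begin{equation*}
U_V(T,s)e^{ik\cdot x}=G_m(T)U_{\widetilde V}(T,s).
\end{equation*}
Since $\widetilde V=V$ up to time $s$, the left side of \eqref{boosts/product} is $G_m(T)$ composed with a product of the same form, with potential $\widetilde V$ and only $m-1$ exponentials. We conclude by induction on $m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear}]
By unitarity and the Riesz--Thorin theorem, we need only consider $p=\infty$. By duality we may take $s<t$. Since $N(V(s+\cdot))\le N(V)$, we may further take $s=0$, and we write $t=T$.

Let $R=1+2eN$ and split $\nu=\nu_1+\nu_2$, where $\nu_1$ is the restriction of $\nu$ to the region $R\sqrt t\,|k|\le1$. This region is symmetric in $k$, so the corresponding potentials $V_1$ and $V_2$ are real. As $R\ge1$, the potential $V_1$ satisfies the hypotheses of Lemma~\ref{low}, while
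\begin{equation*}
\int_0^\infty\!\!\int|\nu_2(t,k)|\,dk\,dt\le RN .
\end{equation*}

Now expand $U_V(T,0)$ by iterating the Duhamel formula around $U_{V_1}$. The series converges in the $L^2$ operator norm. Its $m$th term is the integral of the product \eqref{boosts/product}, formed with $V_1$, against
\begin{equation*}
(-i)^m\prod_{j=1}^m\nu_2(s_j,k_j)\,dk_j\,ds_j\qtq{over}0<s_1<\dots<s_m<T .
\end{equation*}
Each translated potential $V_1^*$ satisfies the hypotheses of Lemma~\ref{low}. For $f,g\in L^1\cap L^2$, Lemmas~\ref{low} and~\ref{boosts} therefore give
\begin{equation*}
|\langle U_V(T,0)f,g\rangle|\le\sum_{m\ge0}\frac{(RN)^m}{m!}\exp\big(\tfrac e2N+e^2N^2\big)(2\pi T)^{-d/2}\|f\|_{L^1}\|g\|_{L^1}.
\end{equation*}
Since $RN=N+2eN^2$, this proves the proposition.
\end{proof}

\subsection{Spacetime bounds for Lorentz data}\label{sec:lorentz}
We next bound the quantity \eqref{intro/A} for the linear flow. We balance an estimate that is favorable at late times against one that is favorable at early times.

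\begin{corollary}\label{lorentz}
Let $d=3$ and let $V$ be admissible with $N=N(V)<\infty$. For all $f\in L^2\cap L^{3/2,2}$,
\begin{equation*}
\int_0^\infty t^{1/4}\|U_V(t,0)f\|_{L^4}^2\,dt\lesssim e^{C(N+N^2)}\|f\|_{L^{3/2,2}}^2 .
\end{equation*}
\end{corollary}

\begin{proof}
Let $\Gamma\ge1$ denote the constant in Proposition~\ref{linear}, so that
\begin{equation}\label{lorentz/decay}
\|U_V(t,s)\|_{L^{4/3}\to L^4}\le\Gamma|t-s|^{-3/4}.
\end{equation}
We have $U_V(t,0)U_V(s,0)^*=U_V(t,s)$, and convolution with $|t|^{-3/4}$ maps $L^{8/5}(\R)$ to $L^{8/3}(\R)$. The $TT^*$ argument thus yields the Strichartz estimate
\begin{equation}\label{lorentz/strichartz}
\|U_V(t,0)f\|_{L^{8/3}_tL^4_x([0,\infty)\times\R^3)}\lesssim\Gamma\|f\|_{L^2}.
\end{equation}

For $j\in\Z$, define the seminorm
\begin{equation*}
a_j(f)=\bigg(\int_{2^j}^{2^{j+1}}t^{1/4}\|U_V(t,0)f\|_{L^4}^2\,dt\bigg)^{1/2}.
\end{equation*}
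Let $f=f_0+f_1$ with $f_0\in L^{4/3}$ and $f_1\in L^2$; note that $f_0\in L^2$ as well. We apply \eqref{lorentz/decay} to $f_0$, and \eqref{lorentz/strichartz} with H\"older's inequality in time to $f_1$. This gives
\begin{equation*}
a_j(f)\lesssim\Gamma\big(2^{-j/8}\|f_0\|_{L^{4/3}}+2^{j/4}\|f_1\|_{L^2}\big).
\end{equation*}
Take the infimum over decompositions, square, and sum in $j$ using \eqref{notation/K}.
\end{proof}

\section{Proof of Theorems~\ref{small} and~\ref{conditional}}

We return to \eqref{SP}. For $0\le T\le\infty$, let
\begin{equation*}
A_T=\int_0^Tt^{1/4}\|u(t)\|_{L^4}^2\,dt .
\end{equation*}
By Theorem~\ref{wp}, this is finite and continuous for $T<\infty$. It controls the potential in precisely the sense required by the linear theory.

\begin{lemma}\label{coulomb}
Let $u$ solve \eqref{SP} and let $0<T\le\infty$. The potential $V^T=1_{\{t\le T\}}V$ is admissible and $N(V^T)\lesssim A_T$. Moreover, $u(t)=U_{V^T}(t,0)u_0$ for $0\le t<T$.
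\end{lemma}

\begin{proof}
With $\rho=|u|^2$, we have $\nu(t,k)=c|k|^{-2}\widehat\rho(t,k)$ for a constant $c$. Treating $|k|\le1$ and $|k|>1$ separately gives
\begin{equation*}
\|\nu(t)\|_{L^1}\lesssim\|\widehat\rho(t)\|_{L^\infty}+\|\widehat\rho(t)\|_{L^2}\lesssim\|u_0\|_{L^2}^2+\|u(t)\|_{L^4}^2,
\end{equation*}
which is locally integrable in time. Thus $V^T$ is admissible, and the formula for $u$ follows from uniqueness for the linear equation. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\begin{equation*}
\int\min\big(1,\sqrt t\,|k|\big)|\nu(t,k)|\,dk\lesssim\bigg(\int_{\R^3}\frac{\min(1,t|k|^2)}{|k|^4}\,dk\bigg)^{1/2}\|\rho(t)\|_{L^2}\lesssim t^{1/4}\|u(t)\|_{L^4}^2 .
\end{equation*}
Integrating over $[0,T]$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conditional}]
Apply Lemma~\ref{coulomb} with $T=\infty$ and then Proposition~\ref{linear} with $s=0$.
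\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
By Lemma~\ref{coulomb} and Corollary~\ref{lorentz}, there is an absolute constant $C_1$ such that
\begin{equation}\label{bootstrap}
A_T\le C_1e^{C_1(A_T+A_T^2)}\|u_0\|_{L^{3/2,2}}^2\qtq{for all}T<\infty .
\end{equation}
Choose $\epsilon_0$ so that $C_1e^{2C_1}\epsilon_0^2\le\frac12$. Then $A_T\le1$ implies $A_T\le\frac12$. As $A_0=0$, continuity shows that $A_T\le\frac12$ for all $T$. Inserting this in \eqref{bootstrap} gives $A(u)\lesssim\|u_0\|_{L^{3/2,2}}^2$. Theorem~\ref{conditional} now yields \eqref{intro/decay} for $t>0$. For $t<0$, apply the same argument to $\overline{u(-t)}$.
\end{proof}

\section{Pseudoconformal theory}

Both scattering theorems are proved in the variable $y=x/t$. Define the unitary operator
\begin{equation*}
[\cM_tg](x)=(it)^{-3/2}e^{i|x|^2/2t}g(x/t).
\end{equation*}
The formula for the free kernel can be written as
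\begin{equation}\label{pc/factor}
e^{it\Delta/2}=\cM_t\,e^{-i\Delta/2t}\mathcal F .
\end{equation}
Consequently, $\cM_tv(t)$ solves the Schr\"odinger equation with potential $V$ if and only if
\begin{equation}\label{pc/v}
iv_t+\frac1{2t^2}\Delta v=Wv,\qtq{where}W(t,y)=V(t,ty).
\end{equation}

The following lemma compares the phase-corrected solution at two times. The freedom to choose $g$ will be essential for large data.

\begin{lemma}[Two-time estimate]\label{two times}
Let $W$ be real with $W,\nabla W\in L^1_{\mathrm{loc}}([1,\infty);L^\infty)$, and let $v\in C([1,\infty);H^1)$ solve \eqref{pc/v}. Set $\Phi(t)=\int_1^tW(s)\,ds$ and $w=e^{i\Phi}v$. For all $1\le t\le T$ and all $g\in H^1$,
\begin{align*}
\|w(T)-w(t)\|_{L^2}^2&\le4\|v(t)\|_{L^2}\|v(t)-g\|_{L^2}\\
&\quad+\int_t^T\|\nabla v(s)\|_{L^2}\bigg(\|\nabla g\|_{L^2}+\int_t^s\|g\nabla W(\tau)\|_{L^2}\,d\tau\bigg)\frac{ds}{s^2}.
\end{align*}
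\end{lemma}

\begin{proof}
The $L^2$ norm of $w$ is conserved, so
\begin{align*}
\|w(T)-w(t)\|_{L^2}^2&=-2\operatorname{Re}\big\langle w(T)-w(t),e^{i\Phi(t)}v(t)\big\rangle\\
&\le4\|v(t)\|_{L^2}\|v(t)-g\|_{L^2}+2\big|\big\langle w(T)-w(t),e^{i\Phi(t)}g\big\rangle\big| .
\end{align*}
Let $g_s=e^{-i[\Phi(s)-\Phi(t)]}g$, so that $\langle w(s),e^{i\Phi(t)}g\rangle=\langle v(s),g_s\rangle$. The function $s\mapsto g_s$ is absolutely continuous in $H^1$ and satisfies $i\partial_sg_s=Wg_s$, while $v$ is absolutely continuous in $H^{-1}$. When we differentiate the pairing, the terms containing $W$ cancel. We are left with
\begin{equation*}
\Big|\frac d{ds}\langle v(s),g_s\rangle\Big|=\frac1{2s^2}\big|\langle\nabla v(s),\nabla g_s\rangle\big| .
\end{equation*}
Finally, $\|\nabla g_s\|_{L^2}\le\|\nabla g\|_{L^2}+\int_t^s\|g\nabla W(\tau)\|_{L^2}d\tau$. Integrating over $[t,T]$ gives the claim.
\end{proof}

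For a solution $u=\cM_tv$ of the repulsive equation, the potential in \eqref{pc/v} is
\begin{equation}\label{pc/phi}
W=t^{-1}\phi,\qtq{where}\phi=|y|^{-1}*|v|^2 .
\end{equation}
We collect the standard consequences of \eqref{intro/pc} in these variables. The $L^3$ bound uses an inequality of Lions \cite{Lions}.

\begin{lemma}[A priori bounds]\label{apriori}
Let $u=\cM_tv$ solve the repulsive equation \eqref{SP} with $u_0\in\Sigma$. Then $v\in C([1,\infty);\Sigma)$ and, for all $t\ge1$,
\begin{equation*}
\|\nabla v(t)\|_{L^2}\lesssim t^{1/2},\qquad\|\nabla\phi(t)\|_{L^2}\lesssim1,\qquad\|v(t)\|_{L^3}^3\lesssim t^{1/2},
\end{equation*}
with constants depending on $u_0$. In addition,
\begin{equation*}
\eta(t):=\bigg(\int_t^\infty\|\nabla v(s)\|_{L^2}^2\,\frac{ds}{s^2}\bigg)^{1/2}\longrightarrow0\qtq{as}t\to\infty .
\end{equation*}
\end{lemma}

\begin{proof}
We have $(x+it\nabla)u=i\cM_t\nabla v$ and $xu=t\cM_t[yv]$, which gives the continuity of $v$ in $\Sigma$. Define
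\begin{equation*}
\cE(t)=t^{-1}\|\nabla v(t)\|_{L^2}^2+\int\phi|v|^2(t)\,dy .
\end{equation*}
Since $\int V|u|^2dx=t^{-1}\int\phi|v|^2dy$, the identity \eqref{intro/pc} says that $(t\cE)'=\int\phi|v|^2dy$. Equivalently,
\begin{equation*}
\cE'(t)=-t^{-2}\|\nabla v(t)\|_{L^2}^2 .
\end{equation*}
Both terms of $\cE$ are nonnegative. Hence each is at most $\cE(1)$, and $\eta(1)^2\le\cE(1)$. To finish, we test $-\Delta\phi=4\pi|v|^2$ against $\phi$ and against $|v|$:
\begin{equation*}
\|\nabla\phi\|_{L^2}^2=4\pi\int\phi|v|^2\,dy\qtq{and}4\pi\|v\|_{L^3}^3\le\|\nabla\phi\|_{L^2}\|\nabla v\|_{L^2}.\qedhere
\end{equation*}
\end{proof}

\section{Proof of Theorems~\ref{critical scattering} and~\ref{large}}

\subsection{Solutions with finite critical norm}
Once $N(V)$ is known to be finite, modified scattering is a linear statement of the kind developed in \cite[Chapter~3]{DG}. Lemma~\ref{two times} gives a short direct proof.

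\begin{proof}[Proof of Theorem~\ref{critical scattering}]
By Lemma~\ref{coulomb}, $N(V)<\infty$. Split $V=V_1+V_2$, where $V_1$ contains the frequencies $\sqrt t\,|k|\le1$. Then $V_2\in L^1_tL^\infty_x$. It follows that $\int_1^tV_2(s,sy)\,ds$ converges uniformly in $y$ and, by the Duhamel formula, that $U_{V_1}(0,t)u(t)$ converges in $L^2$.

Set $W_1(t,y)=V_1(t,ty)$. It now suffices to show that
\begin{equation*}
w(t)=e^{i\int_1^tW_1(s)\,ds}v(t),\qtq{where}v(t)=\cM_t^{-1}U_{V_1}(t,0)f,
\end{equation*}
converges in $L^2$ for every $f\in L^2$. The maps $v(1)\mapsto w(t)$ are linear and unitary, so we may assume that $v(1)\in H^1$. In the rest of the proof, constants may depend on $v(1)$ and $N(V)$.

By the definition of $N(V)$, we have $\|\nabla W_1(t)\|_{L^\infty}\le\sqrt t\,n(t)$ for some $n\in L^1(0,\infty)$. Differentiating \eqref{pc/v} in $y$, we find that $v\in C_tH^1$ and
\begin{equation*}
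\|\nabla v(t)\|_{L^2}\lesssim b(t):=1+\int_1^t\sqrt s\,n(s)\,ds .
\end{equation*}
The function $b$ is nondecreasing and $b(t)\lesssim\sqrt t$. By Fubini's theorem,
\begin{equation*}
\int_1^\infty b(t)^2\,\frac{dt}{t^2}\lesssim\int_1^\infty b(t)\,\frac{dt}{t^{3/2}}=2+2\int_1^\infty n(s)\,ds<\infty .
\end{equation*}
Lemma~\ref{two times} with $g=v(t)$ now gives
\begin{equation*}
\sup_{T\ge t}\|w(T)-w(t)\|_{L^2}^2\lesssim\int_t^\infty b(s)^2\,\frac{ds}{s^2},
\end{equation*}
and the right side tends to zero as $t\to\infty$.
\end{proof}

\subsection{Large data}
For large data we control $\nabla\phi$ uniformly only in $L^2$, so the function $g$ in Lemma~\ref{two times} must be bounded. The lemma tolerates $\|g\|_{L^\infty}$ of size $\sqrt t$. By the $L^3$ bound of Lemma~\ref{apriori}, this is also the height above which $v(t)$ carries little mass.

\begin{proof}[Proof of Theorem~\ref{large}]
All constants in this proof may depend on $u_0$. Let $u=\cM_tv$, let $W$ and $\phi$ be as in \eqref{pc/phi}, and let $w=e^{i\Phi}v$ with $\Phi(t)=\int_1^tW(s)\,ds$. Hardy's inequality gives $\|\phi\|_{L^\infty}+\|\nabla\phi\|_{L^\infty}\lesssim\|v\|_{H^1}^2$, so Lemma~\ref{two times} applies.

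\smallskip
\emph{Step 1: convergence of $w$.} Fix $t\ge1$ and $L\ge1$, and define
\begin{equation*}
g=v(t)\min\bigg(1,\frac{L\sqrt t}{|v(t)|}\bigg).
\end{equation*}
This is the composition of $v(t)$ with the projection onto a disc in the complex plane, which is $1$-Lipschitz. By Lemma~\ref{apriori},
\begin{equation*}
\|\nabla g\|_{L^2}\lesssim\sqrt t,\qquad\|g\nabla W(\tau)\|_{L^2}\lesssim\frac{L\sqrt t}\tau,\qquad\|v(t)-g\|_{L^2}^2\le\frac{\|v(t)\|_{L^3}^3}{L\sqrt t}\lesssim\frac1L .
\end{equation*}
Lemma~\ref{two times} and the Cauchy--Schwarz inequality then show that, for all $T\ge t$,
\begin{align*}
\|w(T)-w(t)\|_{L^2}^2&\lesssim L^{-1/2}+L\sqrt t\int_t^\infty\|\nabla v(s)\|_{L^2}\big(1+\log\tfrac st\big)\frac{ds}{s^2}\\
&\le L^{-1/2}+L\sqrt t\;\eta(t)\bigg(\int_t^\infty\big(1+\log\tfrac st\big)^2\frac{ds}{s^2}\bigg)^{1/2}\\
&\lesssim L^{-1/2}+L\,\eta(t).
\end{align*}
We let $t\to\infty$ and then $L\to\infty$. This shows that $w(t)$ converges in $L^2$ to some $w_+$.

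\smallskip
\emph{Step 2: the logarithmic phase.} By \eqref{pc/v}, every bounded Lipschitz function $\theta$ satisfies
\begin{equation}\label{large/continuity}
\frac d{dt}\int\theta|v|^2\,dy=\frac1{t^2}\int\nabla\theta\cdot\operatorname{Im}(\overline v\nabla v)\,dy .
\end{equation}
By Lemma~\ref{apriori}, the right side is $O(t^{-3/2}\|\nabla\theta\|_{L^\infty})$. Let $B$ be a ball of radius one and take $\theta=|y|^{-1}*\chi$, where $|\chi|\le1_B$. Then $|\theta|+|\nabla\theta|\lesssim1$ and $\int\theta|v|^2=\int\chi\phi$. Integrating \eqref{large/continuity} and taking the supremum over $\chi$, we obtain
\begin{equation*}
\|\phi(T)-\phi(t)\|_{L^1(B)}\lesssim t^{-1/2}\qtq{for}T\ge t\ge1 .
\end{equation*}
By Step 1, $|v(T)|^2\to|w_+|^2$ in $L^1$. Hence $\phi(T)\to\phi_+:=|y|^{-1}*|w_+|^2$ in $L^1(B)$, and so $\|\phi(t)-\phi_+\|_{L^1(B)}\lesssim t^{-1/2}$. As $B$ was arbitrary, the integral
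\begin{equation*}
\Psi(y)=\int_1^\infty\big[\phi(s,y)-\phi_+(y)\big]\frac{ds}s
\end{equation*}
converges absolutely for almost every $y$. Thus $\Phi(t)-\phi_+\log t\to\Psi$ almost everywhere. Define $u_+$ by $\widehat{u_+}=e^{-i\Psi}w_+$, so that $\phi_+=|y|^{-1}*|\widehat{u_+}|^2$. Step 1 and dominated convergence give
\begin{equation}\label{large/profile}
\big\|v(t)-e^{-i\phi_+\log t}\,\widehat{u_+}\big\|_{L^2}\longrightarrow0 .
\end{equation}

\smallskip
\emph{Step 3: scattering in $L^2$.} Let $f(t)=e^{i\phi_+(-i\nabla)\log t}e^{-it\Delta/2}u(t)$. The theorem asserts that $f(t)\to u_+$ in $H^1$. By \eqref{pc/factor},
\begin{equation*}
\widehat f(t)=e^{i\phi_+\log t}e^{i\Delta/2t}v(t).
\end{equation*}
Lemma~\ref{apriori} and weak lower semicontinuity show that $\nabla\phi_+\in L^2$. For $\psi\in C_c^\infty$, we therefore have
\begin{equation*}
\big\|(e^{i\Delta/2t}-1)[e^{-i\phi_+\log t}\psi]\big\|_{L^2}\lesssim t^{-1/2}\big(\|\nabla\psi\|_{L^2}+\|\psi\|_{L^\infty}\|\nabla\phi_+\|_{L^2}\log t\big).
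\end{equation*}
By density, the left side tends to zero for every $\psi\in L^2$, in particular for $\psi=\widehat{u_+}$. Together with \eqref{large/profile}, this shows that $f(t)\to u_+$ in $L^2$.

\smallskip
\emph{Step 4: scattering in $H^1$.} Let $m\ge0$ be bounded and $1$-Lipschitz. Taking $\theta=m^2$ in \eqref{large/continuity} gives
\begin{equation*}
\|mv(T)\|_{L^2}\le\|mv(t)\|_{L^2}+\int_t^T\|\nabla v(s)\|_{L^2}\frac{ds}{s^2}\le\|mv(t)\|_{L^2}+Ct^{-1/2}.
\end{equation*}
By monotone convergence, the same holds for $m_r(y)=(|y|-r)_+$. We let $T\to\infty$, then $r\to\infty$, and then $t\to\infty$. Since $yv(t)\in L^2$, we find that
\begin{equation*}
\lim_{r\to\infty}\limsup_{T\to\infty}\|m_rv(T)\|_{L^2}=0 .
\end{equation*}
Now $|y|=\min(|y|,r)+m_r(y)$ and $|v(T)|\to|\widehat{u_+}|$ in $L^2$. With Fatou's lemma, we deduce that $u_+\in H^1$ and that $\|yv(T)\|_{L^2}\to\|\nabla u_+\|_{L^2}$.

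Finally, $\nabla u=\cM_t[iyv+t^{-1}\nabla v]$, and $t^{-1}\|\nabla v(t)\|_{L^2}\to0$ by Lemma~\ref{apriori}. Therefore
\begin{equation*}
\|\nabla f(t)\|_{L^2}=\|\nabla u(t)\|_{L^2}\longrightarrow\|\nabla u_+\|_{L^2}.
\end{equation*}
In view of Step 3, $f(t)$ converges to $u_+$ weakly in $H^1$, and the norms converge. The convergence is thus strong, which proves the theorem.
\end{proof}

\end{document}
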